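# Symplectic singularities of bounded multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, up to smooth factors, there are only finitely many terminal symplectic singularities of given multiplicity, all dimensions taken together. In particular, only finitely many isolated symplectic singularities of dimension at least 4 have a given multiplicity. More generally, finiteness holds as soon as the Du Val singularities that occur in codimension two are also bounded.

## Introduction

A *symplectic singularity* is a germ $(V,o)$ of a normal complex algebraic variety whose smooth locus carries a closed nondegenerate 2-form $\varphi$ that extends holomorphically to a resolution (*see* [Be00]). We consider germs up to analytic isomorphism. Such a germ is Gorenstein and canonical. At a general point of a codimension two component of its singular locus, it is therefore the product of a Du Val singularity and a smooth germ (*see* [Re80] Corollary 1.14). We write $\mu(V,o)$ for the largest Milnor number of these Du Val singularities. If there are none, for instance if $V$ is terminal, we set $\mu(V,o)=0$.

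Beauville asked for a classification of the isolated symplectic singularities. He showed that those with smooth projective tangent cone are the closures of minimal nilpotent orbits [Be00]. Druel [Dr01] considered, in dimension at least 6, those whose normalized blow-up is a resolution with a reduced and reducible simple normal crossing exceptional divisor. He found only the quotients $\frac13(1,2,\dots,1,2)$. Many other examples are now known, including infinite families with trivial local fundamental group (*see* [BBFJLS21], [Na23], [Ber25], [HKLS26]).

Beauville and Druel both recover the singularity from a special shape of its blow-up. We show that finiteness requires no hypothesis on the blow-up other than a bound on the multiplicity.

**Theorem A.** — *Let $m\ge1$ and $\mu\ge0$ be integers. There are finitely many symplectic singularities $W_1,\dots,W_s$, of dimension at most $2m-2$, such that every symplectic singularity $(V,o)$ of multiplicity at most $m$ with $\mu(V,o)\le\mu$ is isomorphic to the product of some $W_i$ and a smooth germ.*

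**Corollary 1.** — *There are only finitely many isolated symplectic singular points of dimension $\ge4$ with given multiplicity, or with given embedding codimension. There are only finitely many terminal symplectic singularities with given embedding dimension, and in particular with given tangent cone.*

Neither bound in Theorem A can be dropped (*see* §1). The statement also fails for general terminal singularities: the threefolds $xy=z^k+w^k$ all have multiplicity 2.

The closest earlier results bound invariants of another kind. Namikawa [Na16] proved finiteness for conical symplectic varieties of given dimension whose generators have bounded weights. Xu and Zhuang [XZ24] proved boundedness for K-semistable cones of given dimension whose normalized volume is bounded below. These results now apply to all symplectic singularities, because Kaledin's conjecture that they are conical has been proved (*see* [NO25], [XZ26], [Od26]). To our knowledge, no bound on the weights or on the volume in terms of the multiplicity was known. Such a bound is the main point of this paper.

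**Theorem B.** — *For each $m$ there is a computable integer $\kappa$ with the following property. Let $V=\operatorname{Spec}R$ be a conical symplectic variety of positive dimension and of multiplicity at most $m$ at its vertex $o$. Let $l$ be the weight of its symplectic form. Then $R$ is generated by elements of weight at most $(\mu(V,o)+2)^{\kappa}\,l$.*

**Corollary 2.** — *For each $m$ there is an integer $\kappa'$ such that the local fundamental group of the smooth locus of a symplectic singularity $(V,o)$ of multiplicity at most $m$ has order at most $(\mu(V,o)+2)^{\kappa'}$.*

Here is the outline of the proof of Theorem B. Suppose that some generator has very large weight. Rescaling the weights and rounding them down produces a Gorenstein Poisson degeneration $V_0$ of $V$. It carries a second nonnegative grading, which preserves the symplectic form and a primitive $\theta$ of it. A residue computation shows that such a variety cannot be normal. An estimate of discrepancies then shows that $V_0$ has normal crossings along a divisor, and $\theta$ has a pole there. On the other hand, a refinement of Beauville's argument for complete intersections ([Be00] Proposition 1.4) writes an explicit multiple of $\theta$ as a Kähler form on $V$. This expression specializes to $V_0$ and rules out the pole.

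Theorem B does not use Kaledin's conjecture. Theorem A follows from it together with [XZ26] and [Na16].

## 1. Examples

**(1.1)** Let the group of $r$-th roots of unity, $r\ge2$, act on $\mathbf C^n\times\mathbf C^n$ by $\zeta\cdot(z,w)=(\zeta z,\zeta^{-1}w)$. The quotient is an isolated symplectic singularity, and the case $r=3$ is that of [Dr01]. Its ring is minimally generated by the $z_iw_j$ and by the monomials of degree $r$ in $z$ alone or in $w$ alone. Its embedding dimension is thus $n^2+2\binom{n+r-1}{r}$.

For fixed $n\ge2$ we get infinitely many singularities with $\mu=0$. For $n=1$ we get the surfaces $A_{r-1}$, which all have multiplicity 2. The $k$-th symmetric powers of these surfaces embed in the $k$-th symmetric power of $\mathbf C^3$. Hence infinite series of bounded embedding dimension exist in every positive even dimension.

**(1.2)** The surface $A_\mu$ illustrates the construction of §3. Write it as $xy=z^{\mu+1}$, with weights $(\mu+1,\mu+1,2)$. The form $\varphi=dx\wedge dz/x$ has weight 2, so the bound in Theorem B has to grow with $\mu$.

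Putting $X=tx$, $Y=ty$, $Z=z$ gives the family $XY=t^2Z^{\mu+1}$, whose central fibre is a union of two planes. The contraction of $\varphi$ with the Euler field is
$$\theta=(\mu+1)\,dZ-2Z\,dX/X .$$
It has a pole along the double line. The form $Z^\mu\theta=(\mu+1)Z^\mu dZ-2t^{-2}Y\,dX$ is a Kähler form for $t\neq0$, but its expression has a power of $t$ in the denominator. We shall see that no such denominator can appear when the weights are large compared with $\mu$.

## 2. Preliminaries

**(2.1)** A *conical symplectic variety* is an affine variety $V=\operatorname{Spec}R$ with symplectic singularities, together with a grading $R=\bigoplus_{w\ge0}R_w$ such that $R_0=\mathbf C$ and $\varphi$ is homogeneous of weight $l>0$. We use the following notation.

- The dimension of $V$ is $2n$, its vertex is $o$, with maximal ideal $\mathfrak m$ and multiplicity $m$, and $\mu=\mu(V,o)$.
- The elements $x_1,\dots,x_e$ are minimal homogeneous generators of $R$, of weights $d_1\ge\dots\ge d_e$. Thus $R=\mathbf C[x]/I$ with $I\subset\mathfrak n^2$, where $\mathfrak n=(x_1,\dots,x_e)$. We put $c=e-2n$.
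- The Euler vector field is $\xi$, and $\theta=\iota_\xi\varphi$. Thus $d\theta=l\varphi$.

The form $\varphi^n$ generates the dualizing sheaf. The bivector inverse to $\varphi$ defines a Poisson bracket of weight $-l$ on $R$. We use Seidenberg's theorem [Se67]: the derivations of a reduced variety preserve its irreducible components and those of its singular locus.

Let $\alpha$ be a rational form of top degree, and let $v=\operatorname{ord}_E$ for a prime divisor $E$ on a normal model. We put $a_v(\alpha)=\operatorname{ord}_E(\alpha)+1$, and extend $a_v$ by homogeneity to positive multiples of $v$. This number does not change when $v$ is extended to a finite extension of the function field.

**Lemma 2.2.** — *Let $(X,o)$ be a reduced Gorenstein germ of dimension $N$, let $\Theta$ be a generator of $\omega_X$, and let $y_1,\dots,y_N$ be a system of parameters. If $dy_1\wedge\dots\wedge dy_N=j\,\Theta$, then $j\notin(y_1,\dots,y_N)$.*

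*Proof.* — The ring $\mathcal O_X$ is free over $\mathbf C\{y\}$. Under the identification $\omega_X=\operatorname{Hom}_{\mathbf C\{y\}}(\mathcal O_X,\mathbf C\{y\})$, the form $dy_1\wedge\dots\wedge dy_N$ corresponds to the trace. The trace of 1 is a nonzero constant, so the trace does not lie in $(y)\,\omega_X$. ∎

**Lemma 2.3.** — *Let $y_1,\dots,y_{2n}$ be general linear forms in the $x_j$. Then $R_{\mathfrak m}/(y)$ is Gorenstein of length $m$, and $\mathfrak n^m\subset I+(y)$ in $\mathbf C[x]_{\mathfrak n}$. Moreover $c\le m-1$, and $I$ is generated by homogeneous elements that do not lie in $\mathfrak n^{m+1}$.*

*Proof.* — The ideal $(y)$ is a reduction of the maximal ideal of the Gorenstein ring $R_{\mathfrak m}$. This gives the first assertion, hence also the inclusion and the inequality.

Choose homogeneous generators of $I$, and let $I'$ be generated by those that are not in $\mathfrak n^{m+1}$. After localization at $\mathfrak n$, the others lie in $\mathfrak n\,(I+(y))$. So $I+(y)=I'+(y)$ by Nakayama's lemma. The sequence $y$ is regular on $R_{\mathfrak m}$, so $I\cap(y)=(y)I$ and $I=I'+(y)I$. Thus $I=I'$ at the origin, and then everywhere, both ideals being homogeneous. ∎

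**Proposition 2.4.** — *There is a graded Poisson isomorphism $V\simeq W\times\mathbf C^{2k}$, where $W$ is a conical symplectic variety (possibly a point) of dimension at most $2m-2$, and the coordinates of $\mathbf C^{2k}$ have weight less than $l$.*

*Proof.* — Suppose that $\{\mathfrak m,\mathfrak m\}\not\subset\mathfrak m$. We split off a plane by the usual argument (compare [Ka06]). There are homogeneous $p,q\in\mathfrak m$ with $\{p,q\}=1$, and their weights add up to $l$. The derivations $\{p,\cdot\}$ and $\{\cdot,q\}$ commute. They have negative weight, so they are locally nilpotent, and they have $q$ and $p$ as slices. Hence $R=R'[p,q]$, where $R'$ is their common kernel, and $\operatorname{Spec}R'$ is conical symplectic of multiplicity $m$.

By induction we may assume that $\{\mathfrak m,\mathfrak m\}\subset\mathfrak m$. Take $y$ as in Lemma 2.3 and write $dy_1\wedge\dots\wedge dy_{2n}=j\varphi^n$. Up to a constant, $j$ is the Pfaffian of the matrix $(\{y_a,y_b\})$, so $j\in\mathfrak m^n$. But in $R_{\mathfrak m}$ we have $j\notin(y)$ and $\mathfrak m^m\subset(y)$. Thus $n\le m-1$. ∎

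Let $f_1,\dots,f_c\in I$. We define $\delta=\delta(f_1,\dots,f_c)\in R$ by the identity
$$df_1\wedge\dots\wedge df_c\wedge\varphi^n=\delta\;dx_1\wedge\dots\wedge dx_e$$
along $V_{\rm reg}$. Here $\varphi^n$ is lifted locally to the ambient space, and the choice of lift does not matter. The next result shows that $\delta$ controls the failure of 1-forms on $V_{\rm reg}$ to be Kähler forms.

**Proposition 2.5.** — *Let $g\in R$ vanish on the singular locus of $V$, and let $\alpha$ be a regular 1-form on $V_{\rm reg}$. Then there are $h_1,\dots,h_e\in R$ such that*
$$\delta\,g^{\mu}\,\alpha=\sum_j h_j\,dx_j .$$

*Proof.* — Let $\Omega_V^{[1]}$ be the direct image of $\Omega^1_{V_{\rm reg}}$. Let $\mathcal N$ and $\mathcal C$ be the kernel and cokernel of the map $\mathcal O_V^{\,e}\to\Omega_V^{[1]}$ given by the $dx_j$.

Consider first a Du Val singularity $S=\{F=0\}\subset\mathbf C^3$. The conormal sequence gives
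$$\Omega_S^{[1]}/\Omega^1_S=H^1_{\{0\}}(\Omega^1_S)=\ker\big(H^2_{\{0\}}(\mathcal O_S)\xrightarrow{\ dF\ }H^2_{\{0\}}(\mathcal O_S)^3\big).$$
This module is Matlis dual to $\mathcal O_S/(\partial F)$, so its length is the Milnor number of $S$. By the product structure of $V$ in codimension two, $g^\mu$ therefore annihilates $\mathcal C$ on an open set $U\subset V$ whose complement has codimension at least 3. The obstruction to lifting $g^\mu\alpha$ to $H^0(U,\mathcal O_V^{\,e})=R^e$ lies in $H^1(U,\mathcal N)$. It suffices to show that $\delta$ annihilates this group.

On $V_{\rm reg}$, the sheaf $\mathcal N$ is the conormal bundle, of rank $c$. For a local section $\nu$ of $\mathcal N$, define $\delta_i(\nu)$ in the same way as $\delta$, with $df_i$ replaced by $\nu$. This function is regular, since $V$ is normal. Cramer's rule gives
$$\delta\,\nu=\sum_{i=1}^c\delta_i(\nu)\,df_i .$$
So multiplication by $\delta$ on $\mathcal N$ factors through $\mathcal O_V^{\,c}$. Finally $H^1(U,\mathcal O_V)=0$, because $V$ is affine and Cohen–Macaulay and $V\smallsetminus U$ has codimension at least 3. ∎

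For $J\subset\{1,\dots,e\}$ we write $dx_J$ for the wedge product of the $dx_j$ with $j\in J$.

**Lemma 2.6.** — *Let $J$ have $2n-1$ elements, and define $g\in R$ by $\theta\wedge dx_J=g\,\varphi^n$. Then $g$ vanishes on the singular locus of $V$.*

*Proof.* — Let $\pi$ be the Poisson bivector. Up to a constant, $g$ is the value of $\xi\wedge\pi^{n-1}$ on $dx_J$. Let $\Phi$ be a component of the singular locus. Its ideal is stable under $\xi$ and under all Hamiltonian derivations. So $\xi\wedge\pi^{n-1}$ induces an alternating $(2n-1)$-derivation of the domain $\mathcal O(\Phi)$. This is zero, because $\dim\Phi\le2n-2$. ∎

**Lemma 2.7.** — *Let $W$ be a normal affine variety whose ring has a nontrivial grading by the nonnegative integers. If $\theta$ is a $\mathbf C^*$-invariant regular 1-form on $W_{\rm reg}$, then $d\theta$ is not a symplectic form.*

*Proof.* — Assume that it is. Let $\zeta$ be the vector field of the action, and put $h=\theta(\zeta)$. The function $h$ lies in the degree zero part $A$ of the ring. It is not zero, since $dh=-\iota_\zeta d\theta\ne0$. Let $r\ge1$ be the dimension of the general fibre of $W\to\operatorname{Spec}A$.

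*Suppose $r=1$.* — The fixed locus is isomorphic to $\operatorname{Spec}A$. It is therefore a divisor, and it meets $W_{\rm reg}$. At a smooth fixed point, exactly one weight of the tangent space is nonzero. This contradicts the invariance of the volume form defined by $d\theta$.

*Suppose $r\ge2$.* — Let $F$ be an irreducible component of a general fibre. It is a cone, with coordinates $X_j$ of degrees $b_j>0$, and $h$ is a nonzero constant on it. The invariant closed set $F\smallsetminus W_{\rm reg}$ has codimension at least 2 in $F$. So some complete curve in $\operatorname{Proj}\mathcal O(F)$ avoids its image.

Let $C$ be a smooth projective curve covering this one and admitting a rational lift $\sigma:C\dashrightarrow F$. For $p\in C$ put
$$\Delta_p=\max_j\big(-\operatorname{ord}_p(\sigma^*X_j)/b_j\big).$$
After a further finite cover, the divisor $\Delta=\sum\Delta_p\,p$ is integral. The $\sigma^*X_j$ are sections of $\mathcal O_C(b_j\Delta)$ without common zero. They define a nonconstant map to a weighted projective space, so $\deg\Delta>0$.

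If $u$ is a coordinate at $p$, the map $u^{\Delta_p}\cdot\sigma$ is regular at $p$ and takes values in $W_{\rm reg}$. Hence $\sigma^*\theta$ has residue $-h\Delta_p$ at $p$. The residue theorem gives $\deg\Delta=0$, a contradiction. ∎

We also need a one-sided form of Dirichlet's approximation theorem.

**Lemma 2.8.** — *For each $e$ there is a computable integer $\kappa_e$ with the following property. Given integers $M\ge2$ and $d_1\ge\dots\ge d_e>0$, there is a rational number $\tau$ such that $1\le\tau d_1\le M^{\kappa_e}$ and each $\tau d_j$ has fractional part less than $1/M$.*

*Proof.* — Put $a_j=d_j/d_1$, $a_{e+1}=0$ and $Q_j=\lceil 3M/a_j\rceil^{\,j}$. Let $k$ be the least index such that $(Q_k+1)a_{k+1}<1/M$. For $i<k$ we have $1/a_{i+1}\le M(Q_i+1)$. By induction, $Q_k+1\le M^{\kappa_e}$ for some $\kappa_e$ depending only on $e$.

By Dirichlet's theorem there is an integer $q$ with $1\le q\le Q_k$ such that $qa_j$ is within $a_k/3M$ of an integer for all $j\le k$. Define $\tau$ by $\tau d_1=q+1/2M$. For $j\le k$, the fractional part of $\tau d_j$ lies between $a_j/6M$ and $5a_j/6M$. For $j>k$ we have $0<\tau d_j<1/M$. ∎

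## 3. Proof of the theorems

**(3.1)** We begin with Theorem B, and keep the notation of (2.1). By Proposition 2.4 we may assume $1\le n\le m-1$, and then $e\le3m-3$ by Lemma 2.3. Put
$$M=em+6n(\mu+1).$$
It suffices to prove that $d_1\le M^{\kappa_e+1}\,l$. *We assume the contrary.* Take $\tau$ as in Lemma 2.8 and write $\tau d_j=b_j+\varepsilon_j$ with $b_j=\lfloor\tau d_j\rfloor$. Then
$$b_j\ge0,\qquad b_1\ge1,\qquad 0\le\varepsilon_j<1/M,\qquad 0<\tau l<1/M .$$

Put $X_j=t^{b_j}x_j$ and
$$\mathcal R=\mathbf C[X_1,\dots,X_e,t]\subset R[t],\qquad \mathcal V=\operatorname{Spec}\mathcal R\subset\mathbf C^e\times\mathbf C,\qquad V_0=\operatorname{Spec}\mathcal R/(t).$$
The variety $\mathcal V$ is flat over the $t$-line, and $\mathcal V\smallsetminus V_0=V\times\mathbf C^*$.

An element of $R_w\,t^\beta$ is said to have *weight* $w$, *degree* $\beta$ and *excess* $\tau w-\beta$. The excess, written $\operatorname{ex}$, is additive and extends to differential forms. We have $\operatorname{ex}(X_j)=\varepsilon_j$, $\operatorname{ex}(t)=-1$ and $\operatorname{ex}(\varphi)=\operatorname{ex}(\theta)=\tau l$. The sum of the weight and the degree is a positive grading of $\mathcal R$, so it contracts $\mathcal V$ to the origin.

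**Lemma 3.2.** — *A bihomogeneous element of $R[t,t^{-1}]$ of excess less than 1 belongs to $\mathcal R$.*

*Proof.* — It suffices to consider a monomial $x^at^\beta$. We have $\sum a_jb_j\le\tau\sum a_jd_j<\beta+1$, so $\sum a_jb_j\le\beta$. Thus $x^at^\beta=X^a\,t^{\beta-\sum a_jb_j}$ lies in $\mathcal R$. ∎

Let $f_1,f_2,\dots$ be homogeneous generators of $I$ as in Lemma 2.3, of weights $w_1,w_2,\dots$. By the same computation,
$$F_i=t^{\lfloor\tau w_i\rfloor}f_i(t^{-b_1}X_1,\dots,t^{-b_e}X_e)$$
is a polynomial in $X$ and $t$. It vanishes on $\mathcal V$.

Let $x^a$ be a monomial of $f_i$ with $|a|\le m$; there is at least one. Then $\sum a_j\varepsilon_j<m/M\le1$, so $\sum a_jb_j=\lfloor\tau w_i\rfloor$. It follows that
$$F_i\equiv f_i(X)\pmod{(X)^{m+1}},\qquad 0\le\operatorname{ex}(F_i)<m/M. \tag{1}$$

**Proposition 3.3.** — *The variety $\mathcal V$ is Gorenstein, its ideal is generated by the $F_i$, and $\Theta=\varphi^n\wedge dt$ generates $\omega_{\mathcal V}$.*

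*Proof.* — Let $\mathcal O$ be the analytic local ring of $\mathcal V$ at the origin. Let $y$ be the linear forms of Lemma 2.3, now taken in the variables $X_j$. By (1), Lemma 2.3 and Nakayama's lemma, the polynomials $F_i(X,0)$ and $y$ generate the same ideal at the origin as the $f_i(X)$ and $y$. So $\mathcal O/(y,t)$ is a quotient of $R_{\mathfrak m}/(y)$. Hence $\mathcal O$ is a finite $\mathbf C\{y,t\}$-module with at most $m$ generators.

The variety $\mathcal V$ contains the line $X=0$, and it has multiplicity $m$ at the points of this line with $t\ne0$. The finite map $(y,t)$ therefore has degree at least $m$. So $\mathcal O$ is free of rank $m$ over $\mathbf C\{y,t\}$, and $\mathcal O/(y,t)=R_{\mathfrak m}/(y)$. In particular $\mathcal O$ is Gorenstein. The sequence $(y,t)$ is regular on $\mathcal O$, so the $F_i$ generate the ideal of $\mathcal V$ at the origin, as in the proof of Lemma 2.3. Both statements then hold globally, by the contracting action.

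Choose a bihomogeneous generator $\Theta'$ of $\omega_{\mathcal V}$. It differs from $\Theta$ by a unit of $R[t,t^{-1}]$, so we may assume that $\Theta'=t^k\Theta$ with $k\in\mathbf Z$. For $|J|=2n$, write $dX_J\wedge dt=j_J\Theta'$. By Lemma 2.2, some linear combination of the $j_J$ is not in the ideal $(y,t)$ of $\mathcal O$, and this ideal contains $(X)^m$. So some $j_J$, written as a bihomogeneous polynomial, involves a monomial $X^a$ with $|a|<m$ and with no factor $t$. Comparing excesses gives
$$k=\operatorname{ex}(X^a)+n\tau l-\sum_{j\in J}\varepsilon_j .$$
Thus $|k|<(m+2n)/M\le1$, and $k=0$. ∎

**Proposition 3.4.** — *The fibre $V_0$ is reduced. Outside a subset of codimension 2, it is smooth or is locally the union of two smooth branches crossing normally.*

*Proof.* — Let $v$ be a divisorial valuation that is nonnegative on $\mathcal R$. We claim that
$$a_v(\Theta)\ge(1-n\tau l)\,v(t). \tag{2}$$
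Write $\tau=p/q$, adjoin a root $s=t^{1/q}$, and extend $v$. The functions
$$x'_j=s^{pd_j}x_j=s^{pd_j-qb_j}X_j$$
satisfy the equations of $V$, and $v(x'_j)\ge0$. So $v$ has a centre on the model $V\times\mathbf C$ with coordinates $(x',s)$. The pair $(V\times\mathbf C,V\times0)$ is log canonical, and its log canonical sheaf is generated by $s^{pnl}\varphi^n\wedge ds/s$. Hence $a_v(\varphi^n\wedge dt/t)+n\tau l\,v(t)\ge0$, which is (2).

Since $n\tau l<1/6$, we get $a_v(\Theta)>\frac56v(t)$ when $v(t)>0$. This also holds when $v(t)=0$, because $V$ is canonical.

If $\mathcal V$ were not normal, it would be singular along a divisor, and $\Theta$ would have a pole along the conductor in the normalization. This would give a valuation with $a_v(\Theta)\le0$. So $\mathcal V$ is normal with canonical singularities, and the pair $(\mathcal V,\frac56V_0)$ is klt. In particular $V_0$ is reduced.

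Cut $(\mathcal V,V_0)$ with general hyperplanes down to a surface $S$ with a Cartier divisor $C$. The surface $S$ has at worst Du Val singularities, so its minimal resolution $S'$ is crepant. If $C'$ is the pull-back of $C$, the pair $(S',\frac56C')$ is klt. A plane curve germ that is neither smooth nor a node has log canonical threshold at most $5/6$. So $C'$ is nodal and $(S,C)$ is log canonical. Hence $C$ is nodal (*see* [Ko13] Theorem 2.31), which gives the assertion. ∎

**(3.5)** Extend the Poisson bracket and $\xi$ to $R[t,t^{-1}]$ by linearity in $t$. The derivation $\xi$ preserves $\mathcal R$. So does the bracket, by Lemma 3.2, since $\{X_i,X_j\}$ has excess $\varepsilon_i+\varepsilon_j-\tau l<1$.

On the smooth locus of $\mathcal V\to\mathbf C$, the relative form $\varphi^n$ is regular and nowhere zero, by Proposition 3.3. Its pairing with the $n$-th power of the Poisson bivector is a nonzero constant. So the bivector is nondegenerate on the fibres of this locus, and $\varphi$ and $\theta$ extend to it as relative forms.

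Their restrictions to $(V_0)_{\rm reg}$ are a symplectic form $\varphi_0$ and a 1-form $\theta_0$ with $d\theta_0=l\varphi_0$. Both have degree zero. By adjunction, $\varphi_0^n$ generates $\omega_{V_0}$.

**Proposition 3.6.** — *The fibre $V_0$ is normal.*

*Proof.* — As $V_0$ is Cohen–Macaulay, it suffices to rule out a component $D$ of its singular locus of dimension $2n-1$. We work near a general point of $D$. By Proposition 3.4, $V_0$ has two smooth branches there, which cross normally along $D$. Let $B$ be one of them.

*The form $\theta_0$ has a pole along $D$.* — The field $\xi$ and the Hamiltonian fields are derivations of $\mathcal O_{V_0}$, so they are tangent to $B$ and to $D$. The Poisson bivector is thus a section of $\wedge^2T_B(-\log D)$. It is nondegenerate as such, because $\varphi_0^n$ generates $\omega_{V_0}|_B=\omega_B(D)$. Hence $\varphi_0$ and $\theta_0=\iota_\xi\varphi_0$ are logarithmic forms on $(B,D)$. The form $\varphi_0=d\theta_0/l$ is not holomorphic, so the residue of $\theta_0$ along $D$ is not zero.

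*The function $\tilde g$.* — Choose $J$ with $2n-1$ elements such that $dX_J$ restricts to a nonzero form on $D$. Define $\tilde g$ by the identity of relative forms $\theta\wedge dX_J=\tilde g\,\varphi^n$. On $B$, both $\theta_0\wedge dX_J$ and $\varphi_0^n$ have a pole of order exactly one along $D$. So $\tilde g|_B$ is invertible at a general point of $D$. Up to a power of $t$, $\tilde g$ is the function $g$ of Lemma 2.6, and
$$\operatorname{ex}(\tilde g)=\sum_{j\in J}\varepsilon_j-(n-1)\tau l<2n/M .$$

*The function $\tilde\delta$.* — At a general point of $D$, the Cartier divisor $V_0$ of $\mathcal V$ has a hypersurface singularity. So $\mathcal V$ is a local complete intersection there, and its ideal is generated by $c$ of the $F_i$, say $F_1,\dots,F_c$. Define $\tilde\delta$ by
$$dF_1\wedge\dots\wedge dF_c\wedge\Theta=\tilde\delta\;dX_1\wedge\dots\wedge dX_e\wedge dt .$$
Both $\Theta$ and the Poincaré residue of this complete intersection generate $\omega_{\mathcal V}$ at that point, so $\tilde\delta$ is invertible there. Up to a power of $t$, $\tilde\delta$ is the function $\delta=\delta(f_1,\dots,f_c)$. By (1),
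$$\operatorname{ex}(\tilde\delta)=\sum_{i=1}^c\operatorname{ex}(F_i)+n\tau l-\sum_{j=1}^e\varepsilon_j<(cm+n)/M .$$

*Specialization.* — By Proposition 2.5 and Lemma 2.6, we can write $\delta g^\mu\theta=\sum h_j\,dx_j$ on $V_{\rm reg}$. We may take the $h_j\in R$ homogeneous. Multiplying by a power of $t$ gives an identity of relative forms
$$\tilde\delta\,\tilde g^{\,\mu}\,\theta=\sum_j\tilde h_j\,dX_j, \tag{3}$$
with $\tilde h_j\in R[t,t^{-1}]$ bihomogeneous. Each nonzero $\tilde h_j$ satisfies
$$\operatorname{ex}(\tilde h_j)=\operatorname{ex}(\tilde\delta)+\mu\operatorname{ex}(\tilde g)+\tau l-\varepsilon_j<\frac{cm+n+2n\mu+1}{M}\le1 .$$
By Lemma 3.2, all the $\tilde h_j$ lie in $\mathcal R$. We can therefore restrict (3) to $B\smallsetminus D$. The right-hand side extends holomorphically across $D$, whereas the left-hand side has a pole. This is a contradiction. ∎

**(3.7)** *End of the proof of Theorem B.* — The scheme $V_0$ is a normal cone, so it is irreducible. The degree is a nonnegative grading of its ring. This grading is nontrivial, since $b_1\ge1$ and $X_1\neq0$ on $V_0$; indeed all the $F_i$ lie in $(X)^2$. By (3.5), the form $\theta_0$ is invariant and $d\theta_0$ is symplectic. This contradicts Lemma 2.7. So $d_1\le M^{\kappa_e+1}l$, and Theorem B is proved. ∎

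**(3.8)** We turn to Theorem A. The normalized volume $\widehat{\rm vol}(V,o)$ of a klt singularity of dimension $N$ is the infimum of $A(v)^N\operatorname{vol}(v)$ over the valuations $v$ centred at $o$. Here $A$ is the log discrepancy, and $\operatorname{vol}(v)=\lim_k N!\,k^{-N}\dim\mathcal O_{V,o}/\{v\ge k\}$. We use two known results.

(a) ([XZ26] Theorem 6.2; *see* also [Od26] Theorem 1.2 and Corollary 1.3.) *Every symplectic singularity is isomorphic to the vertex of a K-semistable cone $(V,T,\eta)$ that carries a $T$-homogeneous symplectic form.*

Here $T$ is a torus acting on the affine variety $V=\operatorname{Spec}R$. The Reeb vector $\eta$ is a real cocharacter of $T$ that gives positive weight to all nonconstant eigenfunctions. K-semistability implies that the valuation defined by the $\eta$-weights computes $\widehat{\rm vol}(V,o)$ (*see* [LX18]). Thus
$$\widehat{\rm vol}(V,o)=(n\,l(\eta))^{2n}\operatorname{vol}(\eta),$$
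where $l(\eta)$ is the weight of $\varphi$.

(b) ([Na16] Main Theorem.) *For given $n$ and $N$, there are only finitely many conical symplectic varieties of dimension $2n$ whose ring is generated in weights at most $N$.*

We need a lower bound for the weights in (a). It is the Lichnerowicz obstruction of [GMSY07] and [CS18]. We include a proof that allows non-isolated singularities.

**Lemma 3.9.** — *In the situation of* (a), *every nonzero eigenfunction $f\in\mathfrak m$ has $\eta$-weight at least $l(\eta)/2$.*

*Proof.* — Let $G$ be a component of the divisor of $f$; it is $T$-invariant. Consider first the grading defined by an integral cocharacter $\eta'$ whose direction is close to that of $\eta$. Let $d$ and $l$ be the weights of $f$ and $\varphi$ for this grading. For a rational $\gamma>0$, define a valuation centred at $o$ by
$$v\Big(\sum r_w\Big)=\min_w\big(w+\gamma\operatorname{ord}_Gr_w\big),\qquad r_w\in R_w .$$

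On $V\times\mathbf C$, with coordinate $s$ on $\mathbf C$, consider the monomial valuation with weights $\gamma$ along $G\times\mathbf C$ and 1 along $V\times0$. The map $(x,s)\mapsto(s\cdot x,s)$ sends it to the monomial extension of $v$ in which $s$ has value 1. This map pulls $\varphi^n\wedge ds/s$ back to $s^{nl}\varphi^n\wedge ds/s$. Hence $A(v)=nl+\gamma$.

The ideal $\{v\ge k\}$ contains $\sum_{i\ge0}f^iR_{\ge k-i(d+\gamma)}$. Its colength is therefore at most $\sum_i\dim(R/f)_{<k-i(d+\gamma)}$. Since $\dim(R/f)_{<u}\sim d\operatorname{vol}(\eta')\,u^{2n-1}/(2n-1)!$, we obtain
$$\widehat{\rm vol}(V,o)\le(nl+\gamma)^{2n}\,\frac d{d+\gamma}\,\operatorname{vol}(\eta').$$
By homogeneity and continuity, the inequality holds for $\eta'=\eta$ and all real $\gamma\ge0$. It is then an equality at $\gamma=0$. Taking the logarithmic derivative there gives $2/l\ge1/d$. ∎

**(3.10)** *Proof of Theorem A.* — By (a) and Proposition 2.4, every singularity in the statement is the product of a smooth germ and a symplectic singularity of dimension at most $2m-2$. The latter has the same multiplicity and the same invariant $\mu$. So we may assume $1\le n\le m-1$, and we take $V$ as in (a).

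Choose minimal generators $x_1,\dots,x_e$ of $R$ that are $T$-eigenfunctions; we have $e\le3m-3$. Normalize $\eta$ by $l(\eta)=2$, and put $\Lambda=(\mu+2)^\kappa$. Theorem B applies to the integral cocharacters whose direction is close to that of $\eta$, and its bound passes to the limit. Together with Lemma 3.9 this gives
$$1\le d_j(\eta)\le2\Lambda\qquad(1\le j\le e). \tag{4}$$

The proof of Lemma 2.3 shows that $I$ is generated by $T$-homogeneous polynomials that each contain a monomial of ordinary degree at most $m$. By (4), these polynomials have ordinary degree at most $2m\Lambda$. Likewise, each bracket $\{x_i,x_j\}$ is represented by a $T$-homogeneous polynomial of ordinary degree at most $4\Lambda$.

Now regard $(d_1,\dots,d_e,l)$ as unknowns. Require that the chosen generators of $I$ be homogeneous, and that the polynomial representing $\{x_i,x_j\}$ be homogeneous of weight $d_i+d_j-l$. This is a homogeneous linear system with integer coefficients. It belongs to a finite set of systems that depends only on $m$ and $\mu$. It has a positive real solution, given by $\eta$, so it has a positive integral solution.

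Fix one positive integral solution for each system of the finite set that has one. This makes $V$ a conical symplectic variety whose generators have weights bounded in terms of $m$ and $\mu$. We conclude by (b). ∎

**(3.11)** *Proof of Corollary 1.* — An isolated singular point of dimension at least 4 has $\mu=0$ and no smooth factor. So the statement on the multiplicity follows from Theorem A.

A rational singularity of dimension $2n$ and embedding dimension $e$ has multiplicity at most $\binom{e-1}{2n-1}$ (*see* [HW15] Theorem 3.1). This gives the statement on terminal singularities.

It remains to bound the dimension of an isolated singular point in terms of $c=e-2n$. Lift the matrix $(\{x_i,x_j\})$ to a skew-symmetric matrix of functions on $\mathbf C^e$. It vanishes at $o$, because all derivations of $V$ preserve the singular point. The locus where its rank is at most $2n-2$ thus contains $o$, and has codimension at most $\binom{c+2}{2}$ there. Near $o$, this locus meets $V$ only in $o$. Hence $2n\le\binom{c+2}{2}$, so $e$ and the multiplicity are bounded. ∎

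**(3.12)** *Proof of Corollary 2.* — A smooth factor does not change the fundamental group. So we may take $V$ as in (3.10), with $\mu=\mu(V,o)$. By (4), the functions of $\eta$-weight at least $2\Lambda k$ lie in $\mathfrak m^k$. Hence $\operatorname{vol}(\eta)\ge(2\Lambda)^{-2n}$, and
$$\widehat{\rm vol}(V,o)\ge(2n)^{2n}(2\Lambda)^{-2n}.$$
The local fundamental group of the smooth locus has order at most $(2n)^{2n}/\widehat{\rm vol}(V,o)$ (*see* [XZ21] Corollary 1.4). This is at most $(2\Lambda)^{2m-2}$. ∎

## References

[Be00] A. Beauville, *Symplectic singularities*, Invent. Math. 139 (2000), 541–549.

[BBFJLS21] G. Bellamy, C. Bonnafé, B. Fu, D. Juteau, P. Levy, E. Sommers, *A new family of isolated symplectic singularities with trivial local fundamental group*, arXiv:2112.15494.

[Ber25] C. Berry, *A new addition to the zoo of isolated symplectic singularities*, arXiv:2505.24524.

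[CS18] T. Collins, G. Székelyhidi, *K-semistability for irregular Sasakian manifolds*, J. Differential Geom. 109 (2018).

[Dr01] S. Druel, *Singularités symplectiques*, arXiv:math/0111044.

[GMSY07] J. Gauntlett, D. Martelli, J. Sparks, S.-T. Yau, *Obstructions to the existence of Sasaki–Einstein metrics*, Comm. Math. Phys. 273 (2007).

[HKLS26] A. Hanany, G. Kumaran, D. Liu, T. Schedler, *New symplectic singularities from SU(2) gauge theories*, arXiv:2608.06451.

[HW15] C. Huneke, K. Watanabe, *Upper bound of multiplicity of F-rational rings and F-pure rings*, Proc. Amer. Math. Soc. 143 (2015).

[Ka06] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. Reine Angew. Math. 600 (2006).

[Ko13] J. Kollár, *Singularities of the minimal model program*, Cambridge University Press, 2013.

[LX18] C. Li, C. Xu, *Stability of valuations: higher rational rank*, Peking Math. J. 1 (2018).

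[Na16] Y. Namikawa, *A finiteness theorem on symplectic singularities*, Compos. Math. 152 (2016).

[Na23] Y. Namikawa, *A remark on isolated symplectic singularities with trivial local fundamental group*, arXiv:2309.13877.

[NO25] Y. Namikawa, Y. Odaka, *Canonical torus action on symplectic singularities*, preprint, 2025.

[Od26] Y. Odaka, *Symplectic singularity as hyperKähler cone*, arXiv:2610.35510.

[Re80] M. Reid, *Canonical 3-folds*, Journées de géométrie algébrique d'Angers, Sijthoff & Noordhoff, 1980.

[Se67] A. Seidenberg, *Differential ideals in rings of finitely generated type*, Amer. J. Math. 89 (1967).

[XZ21] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).

[XZ24] C. Xu, Z. Zhuang, *Boundedness of log Fano cone singularities and discreteness of local volumes*, preprint, 2024.

[XZ26] C. Xu, Z. Zhuang, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, with an appendix by H. Guenancia, arXiv:2606.02401.
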